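\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{kor}[thrm]{Corollary}
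\theoremstyle{remark}
\newtheorem{bmrk}[thrm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Homological torsion of Bianchi groups]{A Brauer--Siegel theorem for the homological torsion of Bianchi groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the size of the torsion in the first homology of every congruence subgroup of every Bianchi group, for strongly acyclic coefficients. Its logarithm is given by the $L^2$-torsion, up to a power-saving error which is uniform in the imaginary quadratic field. In particular, the torsion of the Bianchi groups themselves grows at the rate of Bergeron and Venkatesh as the discriminant tends to infinity. This solves a problem raised by Raimbault.
\end{abstract}
\maketitle

\section{Introduction}

Our starting point is a theorem of Bergeron and Venkatesh on cocompact arithmetic groups, which we recall for $G=\SL_2(\C)$. For integers $a,b\geq0$ let
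\[
V_{a,b}:=\Sym^a\C^2\otimes\overline{\Sym^b\C^2}.
\]
If $a\neq b$, this representation is strongly acyclic: the Laplacians of the associated flat bundles have a uniform spectral gap. Up to sign, its $L^2$-torsion per unit volume is
\[
c_{a,b}:=\frac{p^3-q^3+3pq(p-q)}{48\pi},\qquad p=a+b+2,\quad q=|a-b|.
\]
Let $a\neq b$, and let $\Gamma_0\subset G$ be a cocompact arithmetic group which preserves a lattice $L$ in the real vector space $V_{a,b}^{\oplus k}$. Let $\Gamma_i\subset\Gamma_0$ be torsion-free subgroups of finite index whose injectivity radii tend to infinity. Then the groups $H_j(\Gamma_i,L)$ are finite and
\begin{equation}\label{BV}
\lim_{i\to\infty}\frac1{\vol(\Gamma_i\backslash\HH^3)}\log\frac{|H_1(\Gamma_i,L)|}{|H_0(\Gamma_i,L)|\,|H_2(\Gamma_i,L)|}=2k\,c_{a,b},
\end{equation}
see \cite[Section 2.2, Theorem 4.5, Section 5.9.3]{BV}. The factor $2$ comes from regarding a complex representation as a real one.

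For Bianchi groups the homology has a free part, and regulators enter. Pfaff \cite{Pf} proved an exponential lower bound for the torsion in suitable sequences of congruence subgroups. Raimbault \cite{Ra2} proved the expected upper bound for cusp-uniform sequences. Further lower bounds are due to M\"uller and Rochon \cite{MR}; see also \cite{Be}, and \cite{PR} for growing weight. All these results concern a fixed number field.

Formula \eqref{BV} resembles the Brauer--Siegel theorem, with the order of the torsion in place of the class number. The closest analogue of that theorem is obtained by letting the field vary. Raimbault \cite[Section 1.3.5]{Ra1} observed that the limit formula persists for sequences of cocompact maximal lattices with quadratic trace field, and he left the case of Bianchi groups open. We settle this case, and we allow the field, the subgroup and the coefficient lattice to vary simultaneously.

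Let $F$ be an imaginary quadratic field of discriminant $-D$, with ring of integers $\OO$. By Humbert's formula,
\begin{equation}\label{Humbert}
\vol(\SL_2(\OO)\backslash\HH^3)=\frac{D^{3/2}\zeta_F(2)}{4\pi^2}.
\end{equation}

\begin{thrm}\label{Main}
Let $a\neq b$. There are constants $C,\delta>0$, depending only on $a$ and $b$, with the following property. Let $F$ be any imaginary quadratic field, let $\Gamma\subset\SL_2(\OO)$ be any congruence subgroup and let $L\subset V_{a,b}$ be any $\Gamma$-invariant lattice. If $a+b$ is odd, assume that $-1\notin\Gamma$. Then
\[
\Bigl|\,\log|H_1(\Gamma,L)_{tors}|-2c_{a,b}\vol(\Gamma\backslash\HH^3)\Bigr|\leq C\vol(\Gamma\backslash\HH^3)^{1-\delta}.
\]
\end{thrm}

The group $\Gamma$ may have torsion, and nothing is assumed about the number or the shape of its cusps. The parity condition only excludes the case in which the centre forces the homology to be killed by $2$.

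\begin{kor}\label{Cor}
Along every sequence of pairwise distinct pairs $(F_i,\Gamma_i)$, with lattices $L_i$ as in Theorem \ref{Main}, one has
\[
\lim_{i\to\infty}\frac{\log|H_1(\Gamma_i,L_i)_{tors}|}{\vol(\Gamma_i\backslash\HH^3)}=2c_{a,b}.
\]
For the Bianchi groups and the adjoint representation there is $\delta>0$ such that
\[
\log|H_1(\SL_2(\OO),\mathfrak{sl}_2(\OO))_{tors}|=\frac{13}{12\pi^3}\,\zeta_F(2)D^{3/2}+O(D^{3/2-\delta}).
\]
\end{kor}

Let us describe the proof. The orbifolds in question do not cover a common base, their cusps degenerate, and they have singular points. We therefore use neither the trace formula nor a Cheeger--M\"uller theorem with cusps. We work with the determinants of the cochain complex of a Voronoi decomposition. The spectral gap implies that only few singular values are small, and that these are at worst polynomially small. The determinants are then given by a local expression. Averaged over random Voronoi decompositions, this expression is a universal constant times the volume, and \eqref{BV} identifies the constant.

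It remains to show that the determinants are accounted for by torsion and not by a regulator. For this we construct Eisenstein cocycles from the Kronecker theta function. They span the cohomology at every level, and their denominators are bounded at all primes, including those which divide the level or the discriminant.

Section \ref{secVor} contains the study of the determinants, and Section \ref{secTors} relates them to the torsion. In Section \ref{secCong} we bound the thin part uniformly in $F$ and $\Gamma$. The Eisenstein classes are constructed in Section \ref{secEis}, and the proof is completed in Section \ref{secProof}.

Several of our tools come from earlier work. Random nets were used to study Betti numbers by Ab\'ert, Bergeron, Biringer and Gelander \cite{ABBG}, following Elek and Bowen. The Benjamini--Schramm convergence of Bianchi orbifolds is due to Raimbault \cite{Ra1}, and character estimates for the thin part appear in \cite{Fr}. Our cocycle is a version of that of Sczech \cite{Sc}, see also \cite{BCG,KS}. We expand it at torsion points as in \cite{BK}, and we avoid its poles as in \cite{DD}. Branchereau \cite{Br} used Sczech's cocycle to bound Eisenstein denominators for trivial coefficients, and Pfaff and Raimbault \cite{PR} used Damerell's integrality theorem \cite{Da} to bound regulators.

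\section{Voronoi complexes and the asymptotics of combinatorial torsion}\label{secVor}

Let $a,b,F,\Gamma$ be as in Theorem \ref{Main}. Let $\bar\Gamma$ be the image of $\Gamma$ in $G/\{\pm1\}$, and let $\kappa$ be the number of cusps of $M:=\Gamma\backslash\HH^3$. Put
\[
I:=[\SL_2(\OO):\Gamma],\qquad Q:=ID^{3/2},
\]
so that $\vol(M)\asymp Q$. The positive constants $A,C,\delta,\epsilon$ and all implied constants depend only on $a,b$ and may change from line to line. A quantity is \emph{polynomially bounded} if it is at most $Q^A$. Let $M_{<R}$ be the image of the set of points which are moved by less than $R$ by some non-trivial element of $\bar\Gamma$, and put $S:=\vol(M_{<3})$.

Since $V_{a,b}\cong V_{b,a}$ over $\R$, we assume that $a>b$. We realize $V:=V_{a,b}$ as the space of polynomials $P(X,T)$ of bidegree $(a,b)$ in a column vector $X$ and a row vector $T$, with the action
\[
(gP)(X,T)=P(g^{-1}X,T\bar g).
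\]
Let $L_0$ be the lattice of polynomials with coefficients in $\OO$. We fix an inner product on $V$ for which $\mathfrak{su}(2)$ acts by skew-Hermitian and $i\,\mathfrak{su}(2)$ by Hermitian operators. For $x=g\SU(2)\in\HH^3$ we put $|v|_x:=|g^{-1}v|$, both on $V$ and on $\C^2$. The operator norm on $\C^2$ at $x$ is denoted by $\|\cdot\|_x$.

For $0\neq v\in F^2$ let $\fa(v)$ be the fractional ideal generated by the coordinates of $v$. The height with respect to the line $\ell=Fv$ is
\[
y_\ell(x):=\Nm\fa(v)/|v|_x^2 .
\]
The horoballs $\{y_\ell>1\}$ are disjoint, since $|v|_x|v'|_x\geq|\det(v,v')|$. The unipotent elements of $\SL_2(\OO)$ which fix $\ell$ are the $\gamma=1+\beta v\det(v,\cdot)$ with $\beta\in\fa(v)^{-2}$. They act on the horosphere $y_\ell=1$ as a lattice of covolume $\sqrt D/2$, and $\gamma$ translates by the distance $\lambda(\gamma):=|\beta|\Nm\fa(v)$. The number $\lambda(\gamma)^2$ is the norm of the ideal generated by the entries of $\gamma-1$. Every other $\gamma\in\SL_2(\OO)$ satisfies $|\Tr\gamma-2|\geq1$. Hence
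\begin{equation}\label{sep}
\|\gamma-1\|_x=\frac{\lambda(\gamma)}{y_\ell(x)}\ \text{ if $\gamma$ is unipotent},\qquad \|\gamma-1\|_x\geq\frac12\ \text{ otherwise}.
\end{equation}

Let $U_\ell$ be the group of unipotent elements in the stabilizer $\Gamma_\ell$. It has index at most $6$. Let $\lambda_\ell$ be the least non-zero value of $\lambda$ on $U_\ell$, so that $1\leq\lambda_\ell\leq Q^A$. Let $\HH_0$ be the complement of the horoballs $B_\ell:=\{y_\ell>10\lambda_\ell\}$. At every point $x\in\HH_0$ the following two properties hold.
\begin{itemize}
\item[(B1)] The number of $\gamma\in\Gamma$ with $d(x,\gamma x)\leq\rho$ is bounded in terms of $\rho$.
\item[(B2)] The lattice $L_0$ has a $\Z$-basis which, together with its dual basis, has polynomially bounded norm at $x$.
\end{itemize}
Indeed, (B1) holds because $\|\gamma-1\|_x\geq1/10$ for all $\gamma\neq1$ in $\Gamma$. For (B2), note that $\OO^2$ has covolume $D/4$ and that its non-zero vectors satisfy $|v|_x\geq Q^{-A}$. By Minkowski's theorem $\OO^2$, and hence $L_0$, has a polynomially bounded basis. The covolume of $L_0$ is independent of $x$, so Cramer's rule bounds the dual basis.

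Put $r:=1/100$. A \emph{net} is an $r$-separated and $3r$-dense subset $\NN$ of $\Gamma\backslash\HH_0$. Given a net, consider the functions
\[
\cosh d(\cdot,p)\quad(p\in\HH_0\text{ above }\NN),\qquad 10\lambda_\ell/y_\ell\quad(\ell\subset F^2).
\]
They are linear in the hyperboloid model. So the regions on which one of them is minimal decompose $\HH^3$ into convex polyhedra. The polyhedron of $p$ lies in $\HH_0$, within distance $3r$ of $p$. The polyhedron of $\ell$ contains $B_\ell$ and lies within distance $r$ of it. Its boundary $\partial_\ell$ is a graph over the horosphere.

Let $K$ be the cell complex formed by the compact polyhedra. It is a contractible manifold whose boundary is the disjoint union of the $\partial_\ell$. By (B1), a ball of radius one meets boundedly many cells. For a cell $\sigma$ let $x_\sigma$ be the barycentre of its vertices in the hyperboloid model. Considering unit balls around these points, one sees that there are $O(\vol M)$ orbits of cells, and that only $O(S)$ of them lie in $\partial K$ or have a non-trivial stabilizer in $\bar\Gamma$. In particular $\kappa\ll S$.

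Let $C^j(K)$ and $C^j(\partial K)$ be the spaces of $\Gamma$-invariant cellular $V$-valued cochains, with
\[
\|c\|^2:=\sum_{\sigma\bmod\Gamma}|c(\sigma)|_{x_\sigma}^2 .
\]
Let $C^j\subset C^j(K)$ consist of the cochains which vanish on $\partial K$. The differentials $d_j:C^j\to C^{j+1}$ have bounded norm. Let $\det'$ denote the product of the non-zero singular values of a real linear map. We define
\[
\tau(\NN):=\sum_{j=0}^2(-1)^{j+1}\log{\det}'d_j .
\]

The constructions and results of this section also apply to a torsion-free cocompact group $\Gamma$ with traces in $\Z[i]$. Such a group satisfies (B1) for the same reason. In that case $K=\HH^3$, and all terms which come from the cusps are absent.

\begin{lem}\label{LemCusp}
For each $\ell$ there are a vertex $x\in\partial_\ell$ and generators $\gamma_1,\gamma_2$ of $U_\ell$ with $\lambda(\gamma_i)\leq Q^A$ such that the following holds. The complex of $U_\ell$-invariant cochains on $\partial_\ell$ is homotopy equivalent to the complex $V\to V^2\to V$ of the presentation $\langle\gamma_1,\gamma_2\mid[\gamma_1,\gamma_2]\rangle$, normed at $x$. The maps and homotopies preserve $L_0$ and have polynomially bounded norm. Consequently:
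\begin{enumerate}
\item every coboundary $c\in C^*(\partial K)$ has a primitive of norm at most $Q^A\|c\|$;
\item the cohomology of $C^*(\partial K)$ has dimension $O(\kappa)$ and is spanned by $L_0$-valued cocycles of polynomially bounded norm.
\end{enumerate}
\end{lem}
\begin{proof}
The torus $U_\ell\backslash\partial_\ell$ has $O(Q)$ cells. Contract a maximal tree and delete the edges of a disjoint maximal tree in the dual graph. One vertex, two edges and one face remain. The resulting cochain maps and homotopies are sums of polynomially many parallel transports along paths of length $O(Q)$ in $\partial_\ell$. Unipotent matrices have polynomial growth, so transport along such a path has polynomially bounded norm.

By (B2), the small complex is given by integer matrices of bounded size with polynomially bounded entries. For this complex (1) and (2) follow from Cramer's rule. They pass to $C^*(\partial K)$ by summing over $\Gamma_\ell/U_\ell$.
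\end{proof}

The next lemma is the place where the spectral gap is used.

\begin{lem}\label{LemPrim}
There is a linear map $J$ from the cocycles in $C^j$ to $C^{j-1}(K)$ such that
\[
dJc=c,\qquad \|Jc\|\leq C\|c\| .
\]
If $c=dc'$ with $c'\in C^{j-1}$, then $Jc-c'$ is a coboundary in $C^*(K)$.
\end{lem}
\begin{proof}
For a cell $\sigma\not\subset\partial K$ let $\sigma^\vee$ be its dual cell. It consists of boundedly many geodesic simplices of the barycentric subdivision. For $c\in C^j$ and almost every $p=(p_0,\dots,p_j)\in(\HH^3)^{j+1}$ put
\[
f_c(p):=\sum_\sigma([p]\cdot\sigma^\vee)\,c(\sigma).
\]
Here $[p]$ is the geodesic simplex spanned by $p$, and the intersection numbers are bounded. Let $\mathcal M_j$ be the space of integrable compactly supported functions on $(\HH^3)^{j+1}$. Let $\partial$ be the alternating sum of the integrations over one variable. Then $\int f_{dc}\,\mu=\int f_c\,\partial\mu$.

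Choose a smooth function $k_p(x)\geq0$ of the distance $d(p,x)$, of integral one and supported in $d(p,x)\leq1$. Put
\[
\mathcal Wc:=\int f_c(p)\,k_{p_0}\,dk_{p_1}\wedge\dots\wedge dk_{p_j}\;dp .
\]
Since $\int dk_p\,dp=0$, this is a cochain map to the invariant $V$-valued differential forms. The form $\mathcal Wc$ has compact support modulo $\Gamma$. It is bounded, together with its derivatives, by the values of $c$ on nearby cells.

Let $\mathcal I$ denote integration of forms over the cells of $K$. Then $\mathcal{IW}c(\sigma)=\int f_c\,\mu_\sigma$, where
\[
\mu_\sigma(p):=\int_\sigma k_{p_0}\,dk_{p_1}\wedge\dots\wedge dk_{p_j}.
\]
The assignment $\sigma\mapsto\mu_\sigma$ is a chain map. We define a second chain map $\sigma\mapsto\mu^0_\sigma$ by subdividing $\sigma$ barycentrically and replacing each vertex by the uniform probability density on a small ball around it. If the common radius of these balls is small enough, moving the vertices within them does not change the intersection numbers of $\sigma$ with the dual cells. Then $\int f_c\,\mu_\sigma^0=c(\sigma)$.

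Define inductively
\[
h\sigma:=k_{x_\sigma}\otimes(\mu_\sigma-\mu^0_\sigma-h\partial\sigma).
\]
Then $\partial h+h\partial=\mu-\mu^0$. The function $h\sigma$ has bounded $L^1$-norm and is supported within bounded distance of $x_\sigma$. Hence $h^*c(\sigma):=\int f_c\,h\sigma$ defines a bounded operator $C^j\to C^{j-1}(K)$, and
\begin{equation}\label{homot}
\mathcal{IW}c-c=dh^*c+h^*dc .
\end{equation}

The Laplacian $\Delta$ on square integrable $V$-valued forms on $M$ is bounded below by a positive constant which depends only on $a,b$. This is \cite[Lemma 4.1]{BV}. Its proof is an estimate for the Casimir operator in unitary representations of $G$, and so it applies to $L^2(\Gamma\backslash G)$ for any discrete $\Gamma$.

Let $c$ be a cocycle and put $\eta:=d^*\Delta^{-1}\mathcal Wc$. Then $d\eta=\mathcal Wc$, $d^*\eta=0$ and $\|\eta\|\leq C\|c\|$. Local elliptic estimates in $\HH^3$ and (B1) give $\|\mathcal I\eta\|\leq C\|c\|$. We put
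\[
Jc:=\mathcal I\eta-h^*c,
\]
so that $dJc=c$ by \eqref{homot}. If $c=dc'$, then $\eta-\mathcal Wc'$ is closed and square integrable, hence equal to $d\zeta$ for a smooth invariant form $\zeta$. By \eqref{homot}, $Jc-c'=d(\mathcal I\zeta+h^*c')$.
\end{proof}

\begin{lem}\label{LemSing}
All non-zero singular values of $d_j$ are at least $Q^{-A}$, and all but $O(S)$ of them are at least $\epsilon$.
\end{lem}
\begin{proof}
The coboundaries $c\in dC^j$ with $Jc|_{\partial K}=0$ form a subspace of codimension $O(S)$ in $dC^j$. They have primitives in $C^j$ of norm at most $C\|c\|$. The second statement follows by the min-max principle.

For an arbitrary $c\in dC^j$, the cochain $Jc|_{\partial K}$ is a coboundary by Lemma \ref{LemPrim}. By Lemma \ref{LemCusp} it equals $dc''$ with $\|c''\|\leq Q^A\|c\|$. Extend $c''$ by zero to $K$. Then $Jc-dc''$ is a primitive of $c$ in $C^j$, of norm at most $Q^A\|c\|$.
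\end{proof}

\begin{prop}\label{PropLocal}
For each integer $R\geq1$ there is a number $\Lambda_R$, depending only on $a,b,R$, with the following property. If $t$ and $E$ are real numbers such that $|\tau(\NN)-t|\leq E$ for all nets $\NN$, then
\[
|t-\Lambda_R\vol(M)|\leq E+C\bigl(e^{-\epsilon R}\vol(M)+R\vol(M_{<CR})+S\log Q\bigr).
\]
\end{prop}
\begin{proof}
Let $B$ be a uniform bound for the operators $d_j^*d_j$. With $y=1-x/B$, put
\[
p_R(x):=\frac12\,(1-y^R)\Bigl(\log B-\sum_{n=1}^R\frac{y^n}n\Bigr).
\]
This polynomial vanishes at $0$ and is $O(R)$ on $[0,B]$. On any fixed compact subinterval of $(0,B]$ it converges exponentially fast to $\frac12\log x$.

For a $j$-cell $\sigma$ let $w(\sigma)$ be $(-1)^{j+1}$ times the real trace of the diagonal block of $p_R(d_j^*d_j)$ at $\sigma$. Then $|w(\sigma)|\leq CR$, and Lemma \ref{LemSing} gives
\begin{equation}\label{locsum}
\tau(\NN)=\sum_{\sigma\bmod\Gamma}w(\sigma)+O\bigl(e^{-\epsilon R}\vol(M)+S(R+\log Q)\bigr).
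\end{equation}
The cells have diameter at most $6r$, and $p_R$ has degree $2R$. So outside $M_{<CR}$ the number $w(\sigma)$ is determined, in a $G$-invariant way, by the points of the net in the ball $B(x_\sigma,R)$.

We now choose the net at random. Take $n$ independent Poisson processes of intensity one on $\Gamma\backslash\HH_0$. From the $i$-th process retain those points which have distance more than $r$ from all its other points and from all points retained earlier. Let $\NN^0$ be the set of retained points. Complete it to a net $\NN$ by successively adding points at distance more than $3r$ from all points chosen so far.

Let $x\notin M_{<3}$ have distance more than $2r$ from the points retained before the $i$-th step. With a fixed positive probability, the $i$-th process has exactly one point in $B(x,2r)$, and this point lies in $B(x,r)$. It is then retained. Hence $d(x,\NN^0)>2r$ has probability at most $e^{-\epsilon n}$.

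If $\NN^0$ is not $3r$-dense in a ball of radius $R+1$, then the set $\{d(\cdot,\NN^0)>2r\}$ contains a nearby ball of radius $r$. For a given ball centred outside $M_{<CR}$, this event therefore has probability $O(e^{2R-\epsilon n})$. We take $n$ proportional to $R$ and so large that this is $O(e^{-2R})$.

Call $\sigma$ regular if $\NN^0$ is $3r$-dense in $B(x_\sigma,R)$. In that case no point has been added in this ball. The irregular cells outside $M_{<CR}$ contribute $O(e^{-R}\vol M)$ to \eqref{locsum} on average. Outside $M_{<CR}$, the signed measure
\[
\sum_{\sigma\text{ regular}}w(\sigma)\,\delta_{x_\sigma}
\]
is obtained from the Poisson processes by a $G$-invariant rule of range $O(R)$. Its expectation therefore agrees locally with that of the same construction on $\HH^3$. The latter is $G$-invariant, so it is a constant $\Lambda_R$ times the volume measure. The cells in $M_{<CR}$ contribute $O(R\vol M_{<CR+2})$. Taking expectations in \eqref{locsum} proves the proposition.
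\end{proof}

\section{Torsion and regulators in the homology}\label{secTors}

We return to a congruence subgroup $\Gamma\subset\SL_2(\OO)$ and an invariant lattice $L\subset V$. We first show that $L$ is close to $L_0$.

\begin{lem}\label{LemLat}
There is a polynomially bounded positive integer $n$ which kills $H_0(\Gamma,L)$ and $H^0(\Gamma,V/L)$, and for which $nL_0\subset L\subset L_0$ after multiplying $L$ by a complex scalar.
\end{lem}
\begin{proof}
For some positive integers $m_\pm\leq I$, the group $\Gamma$ contains the upper, respectively lower, triangular unipotent matrices with off-diagonal entries $m_\pm$ and $m_\pm\sqrt{-D}$. These four elements $\gamma_i$ generate a Zariski dense subgroup of the real group $G$. Since $V\not\cong\bar V$, the real representation $V$ is irreducible with commutant $\C$. Hence the non-empty words in the $\gamma_i-1$ span the simple algebra $\operatorname{End}_\C(V)$ over $\R$, and words of bounded length suffice.

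These words have polynomially bounded entries in $\OO$. So they generate a subgroup of polynomially bounded index $n'$ in the matrix ring $\mathcal E:=\operatorname{End}_\OO(L_0)$. In particular $n'$ lies in the image of the augmentation ideal of $\Gamma$, and it kills both groups.

Moreover $n'\mathcal EL\subset L\subset\mathcal EL$. Being a module over $\mathcal E$, the lattice $\mathcal EL$ equals $\fc L_0$ for an $\OO$-stable lattice $\fc\subset\C$. After scaling, $\fc$ is an integral ideal of norm at most $\sqrt D$. Take $n=n'\Nm\fc$.
\end{proof}

From now on $nL_0\subset L\subset L_0$. We multiply the inner product on $V$ by a constant so that $L$ has covolume one at every point. This constant and its inverse are polynomially bounded, and $\tau(\NN)$ does not change.

Fix a net, and let $C_L^*\subset C^*$ be the subcomplex of $L$-valued cochains. The regulator $\mathcal R_j$ is the covolume of the image of $H^j(C_L^*)$ in $H^j(C^*)$, for the quotient norm. Multiplicativity of covolumes gives, as in \cite[Section 2.2]{BV},
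\begin{equation}\label{ident}
\sum_j(-1)^j\log|H^j(C_L^*)_{tors}|=\tau(\NN)+\sum_j(-1)^j\bigl(\log\mathcal R_j-\log\covol C_L^j\bigr).
\end{equation}

\begin{lem}\label{LemDual}
Poincar\'e duality gives isomorphisms $H^{3-j}(C^*)\cong H_j(\Gamma,V)$. For $j=0,1$,
\[
\log|H^{3-j}(C_L^*)_{tors}|=\log|H_j(\Gamma,L)_{tors}|+O(S).
\]
There is an absolute integer $m\geq1$ such that $mH^2(C_L^*)$ maps into the image of $H_1(\Gamma,L)$.
\end{lem}
\begin{proof}
The dual cells form a deformation retract $K^\vee$ of $K$. Put $C'_*:=C_*(K^\vee)\otimes_{\bar\Gamma}L$. Summation over $\bar\Gamma$ is a chain map $C'_j\to C_L^{3-j}$. Its kernel and cokernel are sums of Tate cohomology groups of cell stabilizers. The stabilizers have bounded order by (B1), and they are trivial for all but $O(S)$ orbits. So the induced map on homology has kernel and cokernel of bounded exponent and of order $e^{O(S)}$.

Since $K^\vee$ is contractible, $H_0(C'_*)=H_0(\Gamma,L)$, and there is an exact sequence
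\[
\bigoplus_{x}H_1(\bar\Gamma_x,L)\to H_1(\bar\Gamma,L)\to H_1(C'_*)\to0,
\]
where $x$ runs over the orbits of vertices of $K^\vee$. The first group has order $e^{O(S)}$. Finally, $H_1(\Gamma,L)\to H_1(\bar\Gamma,L)$ is surjective, and its kernel is a quotient of $L/2L$.
\end{proof}

\begin{prop}\label{PropTors}
For every net one has $\log\mathcal R_2\leq C\kappa\log Q$ and
\[
\log|H_1(\Gamma,L)_{tors}|=\tau(\NN)+\log\mathcal R_2+O(S\log Q).
\]
\end{prop}
\begin{proof}
We estimate the remaining terms of \eqref{ident}. A cell with trivial stabilizer does not contribute to $\log\covol C_L^j$. Any other cell contributes $O(\log Q)$. Indeed, its admissible values form a sublattice of $L$, which is spanned over $\Q$ by the signed sums over the stabilizer of a basis as in (B2).

The groups $H^0(C^*)$ and $H^3(C^*)\cong H_0(\Gamma,V)$ vanish. Lemmas \ref{LemLat} and \ref{LemDual} give $\log|H^3(C_L^*)|=O(S\log Q)$. The group $H^1(C_L^*)$ is torsion-free, because a $0$-cochain which is constant modulo an integer and vanishes on $\partial K$ is divisible by that integer.

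By Lemma \ref{LemPrim}, the connecting map $H^{j-1}(C^*(\partial K))\to H^j(C^*)$ is surjective. By Lemma \ref{LemCusp}, the space $H^j(C^*)$ has dimension $O(\kappa)$ and is spanned by integral classes of polynomially bounded norm. Hadamard's inequality gives $\log\mathcal R_j\leq C\kappa\log Q$ for $j=1,2$.

Finally, let $c\in C_L^1$ be a cocycle with non-zero class. Then $Jc$ is its unique primitive, and $Jc|_{\partial K}$ is non-zero and depends only on the class of $c$ in $H^1(C^*)$. Modulo $L$ the cochain $Jc$ is a constant in $H^0(\Gamma,V/L)$, so $nJc$ is integral. By (B2) and Lemma \ref{LemPrim}, the class of $c$ has norm at least $Q^{-A}$. Minkowski's theorem gives $\log\mathcal R_1\geq-C\kappa\log Q$.
\end{proof}

\section{The thin part for congruence subgroups of Bianchi groups}\label{secCong}

We need bounds for $M_{<R}$ and for $\kappa$ which are uniform in $F$ and $\Gamma$. For $\gamma\neq\pm1$ in $\SL_2(\OO)$ let $\fc(\gamma)$ be the ideal generated by $\gamma_{12}$, $\gamma_{21}$ and $\gamma_{11}-\gamma_{22}$.

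\begin{lem}\label{LemRep}
Let $\pi$ be an irreducible representation of $\SL_2(\widehat\OO)$ of exact level $\fn$. Then $\Nm\fn\ll(\dim\pi)^{21/20}$. The proportion of points of $\SL_2(\OO)/\Gamma$ fixed by an element $\gamma\neq\pm1$ is $O(\Nm\fc(\gamma)^2I^{-1/30})$.
\end{lem}
\begin{proof}
Let $\fp^k$ exactly divide $\fn$, with $k\geq1$. In $\SL_2(\OO/\fp^k)$, the kernel of reduction modulo $\fp^{k-1}$ is generated by conjugates of its upper triangular unipotent elements. So the local component $\pi_\fp$ contains a character of the upper unipotent group of conductor $\fp^k$.

The orbit of this character under the diagonal torus has as many elements as there are squares in $(\OO/\fp^k)^\times$. This number is at least $\Nm\fp^k/16$. For every $\eta>0$, the product of the constants $16$ over the primes dividing $\fn$ is $O_\eta(\Nm\fn^\eta)$, uniformly in $F$. This proves the first statement.

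Next suppose that $\fp^j$ exactly divides $\fc=\fc(\gamma)$, with $j<k$. Then $\gamma$ is a scalar plus the $j$-th power of a uniformizer times a matrix $\gamma_0$ which is not scalar modulo $\fp$. An element which commutes with $\gamma$ modulo $\fp^k$ has the form $x+y\gamma_0$ modulo $\fp^{k-j}$. For given $y$, the condition $\det=1$ is a monic quadratic congruence for $x$, and it has at most $2\Nm\fp^{(k-j)/2}$ solutions.

So the centralizer of $\gamma$ in $\SL_2(\OO/\fp^k)$ has order at most $2\Nm\fp^{3j+3k/2}$. This bound is trivially true for $j\geq k$ as well. By the orthogonality relations, $|\Tr\pi(\gamma)|^2$ is at most the order of the centralizer modulo $\fn$. Hence
\[
|\Tr\pi(\gamma)|\ll\Nm\fc^2\,(\dim\pi)^{4/5}.
\]

Let $m_\pi\leq\dim\pi$ be the multiplicity of $\pi$ in the permutation representation on $\SL_2(\OO)/\Gamma$. By the first statement, the sum of $(\dim\pi)^2$ over all $\pi$ of dimension at most $Y$ is $O(Y^5)$. Since $\sum m_\pi\dim\pi=I$, we get
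\[
\sum_\pi m_\pi(\dim\pi)^{4/5}\ll Y^5+IY^{-1/5}.
\]
The choice $Y=I^{1/6}$ proves the second statement.
\end{proof}

\begin{prop}\label{PropThin}
For $R\geq1$ one has $\vol(M_{<R})\leq e^{AR}Q^{1-\delta}$. Moreover $\kappa\sqrt D\ll Q^{1-\delta}$.
\end{prop}
\begin{proof}
We may assume that $-1\in\Gamma$. We shall prove that
\begin{equation}\label{thin}
\vol(M_{<R})\leq e^{AR}\min(I^{-\delta},D^{-1/3})\vol(M).
\end{equation}
This gives the first statement. It also gives $\kappa\ll QI^{-\delta}$. On the other hand, $M_1:=\SL_2(\OO)\backslash\HH^3$ has $h_F\ll\sqrt D\log D$ cusps \cite[Section 7.2]{EGM}, so $\kappa\leq Ih_F$. The second statement follows, because
\[
\kappa\sqrt D/Q\ll\min(D^{1/2}I^{-\delta},D^{-1/3})\leq I^{-\delta/4}D^{-1/8}.
\]

We first prove the bound in terms of $I$. Let $Y\geq2$, and suppose that $y_\ell(x)\leq Y$ for all $\ell$. By \eqref{sep}, $\|\gamma-1\|_x\geq1/Y$ for all $\gamma\neq1$ in $\SL_2(\OO)$. So at most $(e^RY)^A$ elements $\gamma\neq\pm1$ move $x$ by less than $R$.

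Each of these satisfies $\Nm\fc(\gamma)\leq(e^RY)^A$. If $\pm\gamma$ is unipotent, this follows from \eqref{sep}. Otherwise $\fc(\gamma)$ contains the non-zero number $(\Tr\gamma)^2-4$.

By Lemma \ref{LemRep}, the proportion of the fibre of $M\to M_1$ over $x$ which lies in $M_{<R}$ is at most $(e^RY)^AI^{-1/30}$. The part of $M_1$ on which some height exceeds $Y$ has relative volume at most $Y^{-2}$. We take for $Y$ twice a small power of $I$.

For the bound in terms of $D$ it suffices to treat $M_1$, and we may assume that $D>4$. A point which is moved by less than $R$ by a parabolic element fixing $\ell$ has $y_\ell\geq e^{-R}$. These points fill a volume $O(e^{2R}\sqrt D\,h_F)$.

Any other element $\gamma\neq\pm1$ which moves a point by less than $R$ has a trace $t\neq\pm2$ with $|t|\leq2e^R$. Since $|t^2-4|\geq1$, the point lies within distance $R+O(1)$ of the axis of $\gamma$. It remains to bound, for fixed $t$, the sum over all conjugacy classes of the length of the axis modulo the centralizer.

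Since $\OO^\times=\{\pm1\}$, the algebra $E:=F[\gamma]$ is a quartic field. With $f:=[\OO_E:\OO[\gamma]]$, its discriminant satisfies $f^2|d_E|=D^2|t^2-4|^2$. The $\GL_2(\OO)$-classes of trace $t$ inject into the classes of $\OO[\gamma]$-lattices $\fm\subset E$ modulo $E^\times$, and each splits into at most two $\SL_2(\OO)$-classes. From $f\OO_E\fm\subset\fm\subset\OO_E\fm$ we see that there are at most $2f^{16}h_E$ classes.

Every unit congruent to $1$ modulo $f$ preserves $\fm$, and its square has relative norm one. So each length is $O(f^4R_E)$, where $R_E$ is the regulator of $E$. The class number formula gives $h_ER_E\ll|d_E|^{7/12}$. The total volume is therefore at most $e^{AR}D^{7/6}$, which proves \eqref{thin}.
\end{proof}

\section{Integral Eisenstein classes}\label{secEis}

Let $\Gamma(n)\subset\SL_2(\OO)$ be the principal congruence subgroup of level $n\in\mathbb N$, and put
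\[
\mathcal H:=\varinjlim_nH^1(\Gamma(n),V).
\]
This is a smooth representation of $\SL_2(\widehat\OO)$, and $H^1(\Gamma,V)=\mathcal H^\Gamma$.

We first introduce coordinates at the cusps. For a basis $v_1,v_2$ of $\C^2$ we write $X=X_1v_1+X_2v_2$ and $T_i=T\bar v_i$. Let $0\neq v\in F^2$, and take $v_1=v$ and $\det(v_1,v_2)=1$. Let $U$ be a lattice in the stabilizer of $v$ in $G$. It acts on the space $V_v:=(X_2T_1)^{-1}V_{a+1,b+1}$, which contains $V$.

The invariants of $U$ in $V_v$ and in $V_v/V$ are the joint kernels of $X_2\,\partial/\partial X_1$ and $T_1\,\partial/\partial T_2$. So $V_v^U=V^U$ is one-dimensional, and $(V_v/V)^U$ has the basis
\[
m_1=X_1^{a+1}X_2^{-1}T_1^b,\qquad m_2=X_2^aT_2^{b+1}T_1^{-1},
\]
which does not depend on $v_2$. By duality on the torus, $H^1(U,V)$ has dimension two. Hence the cocycles $\gamma\mapsto\gamma m_k-m_k$ form a basis of it. For $\xi\in\mathcal H$ let $\xi^{(1)}(v)$ and $\xi^{(2)}(v)$ be the coordinates of the restriction of $\xi$ to a sufficiently small $U$.

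For $N\geq3$ the group $\Gamma(N)$ is torsion-free and its cusp groups are unipotent. By Lemma \ref{LemPrim}, $H^1(\Gamma(N),V)$ injects into the cohomology of the boundary. By Poincar\'e duality its image has half the dimension. Thus
\begin{equation}\label{dim}
\dim_\C H^1(\Gamma(N),V)=\kappa(\Gamma(N)).
\end{equation}

Next we recall the Kronecker theta function. Put $\alpha:=\sqrt D/2\pi$ and $\psi(x):=e^{2\pi i(x+\bar x)}$, and let $\fd=\sqrt{-D}\,\OO$ be the different. Let $\sigma,\wp,g_2,g_3$ be the Weierstrass functions and invariants of the lattice $\OO$, and choose $\varpi$ with $\varpi^{12}=g_2^3-27g_3^2$. There is a constant $s_2$ such that $\theta(z):=e^{-s_2z^2/2}\sigma(z)$ satisfies
\[
\theta(z+\lambda)=\pm e^{\bar\lambda(z+\lambda/2)/\alpha}\,\theta(z),\qquad\lambda\in\OO .
\]
The function $\Theta(z,w):=\theta(z+w)/(\theta(z)\theta(w))$ is symmetric, has residue $1$ at $z=0$, and satisfies $\Theta(z+\lambda,w)=e^{\bar\lambda w/\alpha}\Theta(z,w)$. For $z,u\in F$ we expand its translate at the origin:
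\[
k_{z,u}(s,t):=e^{2\pi iu(z+s)-t\bar z}\,\Theta\bigl(z+s,\alpha(2\pi i\bar u+t)\bigr)=\varpi\sum_{i,j\geq-1}e_{ij}\,(\varpi s)^i(\varpi\alpha t)^j .
\]
Terms with $i=-1$ occur only if $z\in\OO$, and terms with $j=-1$ only if $u\in\fd^{-1}$.

We call an algebraic number \emph{$n$-small} if it becomes integral after multiplication by $(CnD)^A$ and if all its conjugates have modulus at most $(ne^{\sqrt D})^A$. Here $A$ and $C$ are integers depending only on $a,b$. The following lemma is an effective form of Damerell's theorem.

\begin{lem}\label{LemTheta}
If $nz\in\OO$ and $nu\in\fd^{-1}$, then the $e_{ij}$ with $i\leq a+1$ and $j\leq b+1$ are $n$-small.
\end{lem}
\begin{proof}
Put $w:=\sqrt{-D}\,\bar u\in n^{-1}\OO$ and $\theta_x(s):=e^{-\bar xs/\alpha-|x|^2/2\alpha}\,\theta(x+s)$. Then
\[
k_{z,u}(s,t)=e^{(\bar zw-z\bar w)/2\alpha}\,\frac{\theta_{z+w}(s+\alpha t)}{\theta_z(s)\,\theta_w(\alpha t)},
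\]
and the first factor is a root of unity. If $x\in\OO$, then $\theta_x(s)=\pm\theta(s)=\pm s+\dots$, and the coefficients are universal rational polynomials in $s_2,g_2,g_3$. If $x\notin\OO$, put $\mathsf E(x):=\theta'(x)/\theta(x)-\bar x/\alpha$. Then
\[
\theta_x(s)=\theta_x(0)\exp\Bigl(\mathsf E(x)s-(\wp(x)+s_2)\frac{s^2}2-\wp'(x)\frac{s^3}6-\dots\Bigr),
\]
where the higher derivatives of $\wp$ are universal polynomials in $\wp,\wp',g_2$.

Let $x\in n^{-1}\OO\setminus\OO$. Up to a root of unity, $\varpi\theta_x(0)$ is the value of a Siegel function. Consider
\[
\varpi\theta_x(0),\quad\frac n{\varpi\theta_x(0)},\quad\frac{2n\mathsf E(x)}\varpi,\quad\frac{12n^2\wp(x)}{\varpi^2},\quad\frac{n^3\wp'(x)}{\varpi^3},\quad\frac{12g_2}{\varpi^4},\quad\frac{216g_3}{\varpi^6}
\]
as functions of a lattice with a non-zero $n$-torsion point. Their classical $q$-expansions have algebraic integer coefficients; see \cite[Chapter 2]{KL} for the Siegel functions. Their $12n$-th powers are modular functions without poles in the upper half-plane. These powers are permuted by $\SL_2(\Z)$ and by the Galois action on $q$-expansions. So, as $x$ varies, the powers of each type are the roots of a monic polynomial over $\Z[j]$.

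The number $j(\OO)$ is an algebraic integer. Its conjugates are values of $j$ at points of the standard fundamental domain with imaginary part at most $\sqrt D/2$. At such points the $q$-expansions bound the displayed functions by $Cn^3e^{C\sqrt D}$. So their values at $\OO$ are $n$-small.

It remains to treat $s_2$. Let $\beta\in\OO$ be non-zero. The difference
\[
\beta\mathsf E(\beta z)-\sum_{x\in\beta^{-1}\OO/\OO}\mathsf E(z+x)
\]
is entire, periodic and odd, hence zero. Differentiate, let $z\to0$, and take $\beta=\sqrt{-D}$. This gives $-2Ds_2=\sum_{x\neq0}\wp(x)$, a sum over $D-1$ points killed by $D$. So $s_2/\varpi^2$ is $n$-small as well, and the lemma follows.
\end{proof}

Let $v_1,v_2\in\OO^2$ be linearly independent, and put $\nu:=\det(v_1,v_2)$. For a column vector $Z$ and a row vector $W$, with coordinates defined as for $X$ and $T$, put
\[
\Phi(v_1,v_2)(Z,W):=\frac1\nu\sum_{\mu\in\OO^2/(\OO v_1+\OO v_2)}e^{W\bar\mu}\,\Theta(Z_1-\mu_1,\alpha W_1)\,\Theta(Z_2-\mu_2,\alpha W_2).
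\]
For non-zero proportional vectors put $\Phi(v_1,v_2):=0$. Let $\lambda\in\OO^2$, and let $u$ be a row vector with entries in $\fd^{-1}$. The transformation law of $\Theta$ gives
\begin{equation}\label{quasi}
\Phi(Z+\lambda,W)=e^{W\bar\lambda}\,\Phi(Z,W),\qquad\Phi(Z,W+2\pi i\bar u)=e^{-2\pi iuZ}\,\Phi(Z,W).
\end{equation}

\begin{lem}\label{LemCoc}
For all non-zero $v_1,v_2,v_3\in\OO^2$ one has
\[
\Phi(v_1,v_2)+\Phi(v_2,v_3)=\Phi(v_1,v_3).
\]
\end{lem}
\begin{proof}
Fix a generic $W$. An entire function $f$ with $f(Z+\lambda)=e^{W\bar\lambda}f(Z)$ vanishes, because $e^{-\bar WZ}f(Z)$ is bounded and has a non-trivial multiplier. The same holds on a line $\C v_1$ with its lattice $\C v_1\cap\OO^2$.

The function $\Phi(v_1,v_2)$ is antisymmetric in $v_1,v_2$. Its poles are simple and lie along the $\C v_i+\OO^2$. The restriction of $\det(v_1,Z)\Phi(v_1,v_2)$ to the line $Z=xv_1$ is the sum of $e^{W_1\bar\mu_1}\Theta(x-\mu_1,\alpha W_1)$ over those $\mu_1\in F/\OO$ with $\mu_1v_1\in\OO^2$. This function has the multiplier \eqref{quasi}, simple poles at the lattice points of the line, and principal part $1/x$ at the origin. These properties determine it.

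Hence the polar part of $\Phi(v_1,v_2)$ along $\C v_1+\OO^2$ depends only on the line $\C v_1$. The difference of the two sides of the asserted identity is therefore entire, and so it vanishes.
\end{proof}

A pair $(z,u)$ is \emph{admissible of denominator $n$} if $z\in n^{-1}\OO^2\setminus\OO^2$ and if $u$ is a row vector whose entries lie in $n^{-1}\fd^{-1}$, but not both in $\fd^{-1}$. For such a pair put
\[
\Phi_{z,u}(X,T):=e^{2\pi iu(z+X)-T\bar z}\,\Phi(z+X,2\pi i\bar u+T).
\]
Then
\begin{equation}\label{expand}
\Phi_{z,u}(v_1,v_2)=\frac1\nu\sum_\mu\psi(u\mu)\,k_{z_1-\mu_1,\,uv_1}(X_1,T_1)\,k_{z_2-\mu_2,\,uv_2}(X_2,T_2).
\end{equation}
Let $P_{z,u}(v_1,v_2)$ be the part of bidegree $(a,b)$ of this Laurent series, divided by the period $\Omega:=\varpi^{a+b+2}\alpha^b$. It is a rational function whose denominator divides $X_1X_2T_1T_2$. It satisfies the relation of Lemma \ref{LemCoc}, and
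\[
\gamma P_{z,u}(v_1,v_2)=P_{\gamma z,u\gamma^{-1}}(\gamma v_1,\gamma v_2),\qquad\gamma\in\SL_2(\OO).
\]
By \eqref{quasi}, $P_{\gamma z,u\gamma^{-1}}=P_{z,u}$ for $\gamma\in\Gamma(n^2)$.

Call $v\in\OO^2$ \emph{good} if $\det(v,z)\notin\OO$ and $uv\notin\fd^{-1}$. This property is preserved by $\Gamma(n^2)$. If $v_1$ is good, then $X_2$ and $T_1$ do not occur in the denominator, and symmetrically for $v_2$. Any two of the vectors $(1,0)^t$, $(0,1)^t$, $(1,1)^t$ form a basis of $\OO^2$, so each condition fails for at most one of them. Hence one of them, say $v_0$, is good. We define
\[
\xi_{z,u}(\gamma):=P_{z,u}(v_0,\gamma v_0)\in V,\qquad\gamma\in\Gamma(n^2).
\]
This is a cocycle, and replacing $v_0$ by any other good vector does not change its class. So $\SL_2(\OO)$ permutes the classes $\xi_{z,u}\in\mathcal H$ of denominator $n$.

Let $\mathcal V$ be the set of $\SL_2(\OO)$-translates of the non-zero $v\in\OO^2$ with $|v|^2\leq D$. Every line in $F^2$ meets $\mathcal V$. Indeed, the orbits of lines correspond to the ideal classes, and each class contains an ideal with generators $p$ and $(q+\sqrt{-D})/2$, where $|q|\leq p\leq\sqrt{D/3}$.

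\begin{prop}\label{PropInt}
Let $(z,u)$ be admissible of denominator $n$. The values of the cocycle $(CnD)^A\xi_{z,u}$ have algebraic integer coefficients. For $v\in\mathcal V$ and $k=1,2$, all conjugates of $\xi_{z,u}^{(k)}(v)$ have modulus at most $(ne^{\sqrt D})^A$.
\end{prop}
\begin{proof}
Fix $\gamma\in\Gamma(n^2)$ and a rational prime $p$. A projective line over a finite field has at least three points. By the Chinese remainder theorem there is therefore $v\in\OO^2$ such that $\det(v_0,v)$ and $\det(v,\gamma v_0)$ are prime to $p$. We have
\begin{equation}\label{split}
\xi_{z,u}(\gamma)=P_{z,u}(v_0,v)+P_{z,u}(v,\gamma v_0).
\end{equation}

In the expansion \eqref{expand} of either term, the torsion points are killed by $n|\nu|^2$, where $|\nu|^2$ is prime to $p$. The linear forms $X_i$ and $T_i$ have Gauss norm one at every place above $p$. By Lemma \ref{LemTheta}, both terms have Gauss norm at most one after multiplication by $(CnD)^A$. Since $p$ is arbitrary, the first statement follows.

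For the second statement we may assume that $|v|^2\leq D$. If $\gamma$ fixes $v$, then \eqref{split} reads $\xi_{z,u}(\gamma)=\gamma P-P$ with $P:=P_{z,u}(v,v_0)\in V_v$. In particular $P$ is invariant modulo $V$, and
\begin{equation}\label{polar}
P\equiv\xi^{(1)}_{z,u}(v)\,m_1+\xi^{(2)}_{z,u}(v)\,m_2\pmod V .
\end{equation}
If $v$ is proportional to $v_0$, then $P=0$. Otherwise $1\leq|\nu|^2\leq2D$, and \eqref{expand} has $|\nu|^2$ terms. The bound follows from Lemma \ref{LemTheta}.
\end{proof}

\begin{prop}\label{PropSpan}
For $N\geq3$, the span of the classes $\xi_{z,u}$ of denominator at most $2N^3D^3$ contains $H^1(\Gamma(N),V)$.
\end{prop}
\begin{proof}
For a bounded function $\varphi$ on $F^2$ which is supported in a lattice, put
\[
\Sigma\varphi(v):=\sum_{y\in F^\times}\varphi(yv)\,\bar y^{\,b}\,y^{-a-2},\qquad 0\neq v\in\OO^2 .
\]
The series converges absolutely because $a>b$. Let $\varphi_{z,u}(x):=\psi(u(z+x))\one_{\OO^2}(z+x)$. We claim that
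\begin{equation}\label{const}
\xi^{(1)}_{z,u}=-\frac1{b!\,\Omega}\,\Sigma\varphi_{z,u}.
\end{equation}

Both sides vanish at $v$ unless $z\in Fv+\OO^2$. In that case let $\rho(s,t)$ be the restriction of $\det(v,X)\Phi_{z,u}(v,v_0)$ to $X=sv$, where $t=T\bar v$. Equation \eqref{polar} holds for every $v$, and it shows that $\Omega\,\xi^{(1)}_{z,u}(v)$ is the coefficient of $s^{a+1}t^b$ in $\rho$.

By the proof of Lemma \ref{LemCoc}, the poles of $\rho$ in $s$ are simple, and the residue at $s=y$ is $\varphi_{z,u}(yv)e^{t\bar y}$. Moreover, $\rho$ has at most a simple pole at $t=0$, and
\[
\rho(s+\lambda,t)=\psi(\lambda uv)e^{t\bar\lambda}\rho(s,t),\qquad\lambda\in\OO .
\]
So the coefficient $\rho_b(s)$ of $t^b$ is $O(|s|^{b+1})$ on the boundaries of large period parallelograms which avoid the poles. Since $a>b$, the integral of $\rho_b(s)s^{-a-2}$ over these boundaries tends to zero. The residue theorem gives \eqref{const}.

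Let $\mathcal F$ be the finite-dimensional space spanned by the $\Sigma\varphi_{z,u}$ with denominators as in the proposition. Let $x\in m^{-1}\OO^2\setminus\OO^2$ with $m\leq N\sqrt D$, and put $t:=1+m\sqrt{-D}$. The function
\[
\varphi:=\one_{x+\OO^2}-|t|^4\,\one_{tx+t\OO^2}
\]
is supported on $x+\OO^2$, is periodic modulo $|t|^2\OO^2$ and has mean zero. So it is a combination of the $\varphi_{-x,u}$ with $(-x,u)$ admissible of denominator $m|t|^2\leq2N^3D^3$. We have
\[
\Sigma\varphi=(1-\bar t^{\,b+2}t^{-a})\,\Sigma\one_{x+\OO^2}.
\]
The factor is non-zero, because $|t|>1$ and $\bar t/t$ is not a root of unity. Hence $\Sigma\one_{x+\OO^2}\in\mathcal F$.

Dilating a function by an element of $F^\times$ multiplies its image under $\Sigma$ by a non-zero constant. Every ideal class contains an integral ideal of norm at most $\sqrt D$. It follows that $\Sigma\one_{x+N\fc\OO^2}\in\mathcal F$ for every fractional ideal $\fc$ and every $x\in\fc\OO^2\setminus N\fc\OO^2$.

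Now fix $v\neq0$ in $\OO^2$ and put $\fa:=\fa(v)$. By strong approximation for the stabilizer of $v$, the orbit $\Gamma(N)v$ consists of the $x\in v+N\fa\OO^2$ with $\fa(x)=\fa$. M\"obius inversion gives
\[
\one_{\Gamma(N)v}=\sum_{(\fm,N)=1}\mu(\fm)\,\one_{(v+N\fa\OO^2)\cap\fm\fa\OO^2}.
\]
Each set on the right is a non-zero coset of $N\fm\fa\OO^2$ in $\fm\fa\OO^2$. After applying $\Sigma$, the sum converges pointwise by the divisor bound. Hence $\Sigma\one_{\Gamma(N)v}\in\mathcal F$.

This function is $\Gamma(N)$-invariant and is supported on the lines equivalent to $Fv$. It takes the value $1$ at $v$, because $1$ is the only unit congruent to $1$ modulo $N$. By \eqref{const}, and after averaging over $\Gamma(N)$, our span contains one class in $H^1(\Gamma(N),V)$ for each cusp, and these classes are linearly independent. They form a basis by \eqref{dim}.
\end{proof}

\section{Proof of Theorem \ref{Main} and Corollary \ref{Cor}}\label{secProof}

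We first bound the remaining regulator from below.

\begin{prop}\label{PropReg}
For every net one has $\log\mathcal R_2\geq-C\kappa(\sqrt D+\log Q)$.
\end{prop}
\begin{proof}
An irreducible constituent of $\mathcal H$ with a non-zero $\Gamma$-fixed vector has dimension at most $I$. By Lemma \ref{LemRep} it is fixed by $\Gamma(N)$ for some $3\leq N\leq CI^2$. By Proposition \ref{PropSpan}, the space $H^1(\Gamma,V)$ is therefore spanned by the transfers from $\Gamma\cap\Gamma(n^2)$ to $\Gamma$ of the classes $(CnD)^A\xi_{z,u}$ with polynomially bounded denominator $n$.

Let $\xi$ be such a transfer. By Proposition \ref{PropInt} it is represented by a cocycle with algebraic integer coefficients. In $\mathcal H$ it is a sum of at most $n^{12}$ translates of $(CnD)^A\xi_{z,u}$. Let $\iota\in\operatorname{Gal}(\overline\Q/F)$ act on the coefficients of polynomials. This action commutes with $\SL_2(\OO)$ and with taking coordinates at a cusp. Hence
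\begin{equation}\label{house}
|(\iota\xi)^{(k)}(v)|\leq Q^Ae^{A\sqrt D},\qquad v\in\mathcal V,\quad k=1,2 .
\end{equation}

Fix a non-degenerate invariant complex bilinear form on $V$ with integer values on the monomials. It induces a perfect pairing between $H^1(\Gamma,V)$ and $H_1(\Gamma,V)\cong H^2(C^*)$. Let $\zeta\neq0$ lie in the image of $H^2(C_L^*)$. Then $\langle\xi,\zeta\rangle\neq0$ for one of the above classes $\xi$. By Lemma \ref{LemDual}, $m\langle\xi,\zeta\rangle$ is an algebraic integer. Its norm to $F$ has modulus at least one. So for some $\iota$ we have
\[
|\langle\iota\xi,\zeta\rangle|\geq1/m .
\]

Let $c\in C^2$ be any cocycle representing $\zeta$. Then $\zeta$ is the image of $Jc|_{\partial K}$ under the connecting map. So $\langle\iota\xi,\zeta\rangle$ is a sum over the cusps, with bounded weights, of the cup products of $Jc$ and $\iota\xi$ on the tori $U_\ell\backslash\partial_\ell$.

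We compute such a cup product in the small complex of Lemma \ref{LemCusp}. Choose $v_1\in\mathcal V\cap\ell$, and choose $v_2$ orthogonal to $v_1$ at the vertex $x$, with $\det(v_1,v_2)=1$. The norms $|v_i|_x$ lie between $Q^{-A}$ and $Q^A$. Hence the vectors $\gamma_im_k-m_k$ have polynomially bounded norm at $x$. Together with \eqref{house} and Lemma \ref{LemPrim}, this gives
\[
1/m\leq|\langle\iota\xi,\zeta\rangle|\leq Q^Ae^{A\sqrt D}\|c\| .
\]

Thus every non-zero integral class in $H^2(C^*)$ has norm at least $Q^{-A}e^{-A\sqrt D}$. This space has dimension $O(\kappa)$, and the proposition follows from Minkowski's theorem.
\end{proof}

Next we identify the constants of Proposition \ref{PropLocal}.

\begin{lem}\label{LemConst}
One has $|\Lambda_R-2c_{a,b}|\leq Ce^{-\epsilon R}$.
\end{lem}
\begin{proof}
Let $\Gamma_0$ be the group of units of norm one in a maximal order of a quaternion division algebra over $\Q(i)$. Its representation on $V$ can be realized over a finite extension of $\Q(i)$, say of degree $k$. So $\Gamma_0$ preserves a lattice $L$ in $V^{\oplus k}$.

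Let $\Gamma_i\subset\Gamma_0$ be torsion-free principal congruence subgroups whose injectivity radii tend to infinity. Their complexes are acyclic by Lemma \ref{LemPrim}, and all cell stabilizers are trivial. So \eqref{ident} and Poincar\'e duality give, for every net,
\[
k\,\tau(\NN)=\log\frac{|H_1(\Gamma_i,L)|}{|H_0(\Gamma_i,L)|\,|H_2(\Gamma_i,L)|}.
\]
Apply Proposition \ref{PropLocal} with $E=0$, divide by the volume and let $i\to\infty$. The lemma follows from \eqref{BV}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Put $t:=\log|H_1(\Gamma,L)_{tors}|$. By Propositions \ref{PropTors}, \ref{PropReg} and \ref{PropThin}, every net satisfies
\[
|\tau(\NN)-t|\ll S\log Q+\kappa\sqrt D\ll Q^{1-\delta}.
\]
Proposition \ref{PropLocal}, Lemma \ref{LemConst} and Proposition \ref{PropThin} now give, for every integer $R\geq1$,
\[
|t-2c_{a,b}\vol(M)|\ll e^{-\epsilon R}Q+e^{AR}Q^{1-\delta}.
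\]
We take $R=\lceil\delta\log Q/(2A)\rceil$. Both terms then save a fixed power of $Q$, and $Q\asymp\vol(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
By \eqref{Humbert} and the finite generation of $\SL_2(\OO)$, only finitely many pairs $(F,\Gamma)$ have covolume below a given bound. So the first statement follows from Theorem \ref{Main}. For the second, $\mathfrak{sl}_2(\OO)$ is an invariant lattice in $V_{2,0}$, and $2c_{2,0}=13/(3\pi)$.
\end{proof}

\begin{bmrk}
We do not prove the conjecture of Bergeron and Venkatesh for $a=b$, which includes trivial coefficients. In that case there is no spectral gap, so Lemma \ref{LemPrim} fails. Cusp forms then also contribute to the regulator, and Section \ref{secEis} gives no control of them. Our constants are not uniform in the weight $(a,b)$.
\end{bmrk}

\end{document}
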